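\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\Reach}{Reach}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\DAGW}{DAG\text{-}w}
\newcommand{\bd}{\partial}
\newcommand{\pre}[1]{[{<}\,#1]}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{The monotonicity cost of DAG-width is linear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Berwanger et al.\ characterise DAG-width by a cops and robber game in
which the cops may never let the robber regain lost ground. Kreutzer and
Ordyniak showed that this restriction can increase the number of cops.
This leads to the question of how large the increase can be.

We prove that it is at most a constant factor: if $k$ cops can capture the
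robber on a digraph, then $314k$ cops can do so with a monotone strategy.

We then use the proof to approximate DAG-width. Given a digraph on $n$
vertices and a number $k$, we can in time $2^{O(k\log k)}n^{O(1)}$ either
conclude that the DAG-width exceeds $k$ or find a monotone winning
strategy for $O(k)$ cops. So DAG-width, whose exact computation is
\textsc{PSpace}-complete, has a fixed-parameter constant factor
approximation.
\end{abstract}

\section{Introduction}

Two facts make tree width convenient to work with. The first is the theorem
of Seymour and Thomas~\cite{ST93} that cops who can capture a visible robber
can also do so monotonically, that is, without ever enlarging the part of
the graph available to him. Consequently, every winning strategy yields a
decomposition, and if there is no good decomposition, then the robber has a
winning strategy that explains why. The second is that tree width can be
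approximated within a constant factor by a simple fixed-parameter
algorithm~\cite{RS95}.

Several width measures carry these ideas over to digraphs, among them
directed tree width~\cite{JRST01}, directed path width~\cite{Barat06},
DAG-width~\cite{BDHKO12} and Kelly-width~\cite{HK08}. For directed tree
width both facts survive up to constant factors~\cite{JRST01,CLMS22}. For
directed path width, monotonicity was established by
Bar\'at~\cite{Barat06}, up to one additional cop.

This paper is about DAG-width. Its game is the direct translation of the
tree width game, with a robber who runs along directed paths, and the
DAG-width is the number of cops needed for a \emph{monotone} winning
strategy. Kreutzer and Ordyniak~\cite{KO11} found digraphs on which
monotonicity increases the number of cops by a factor approaching $4/3$.
Whether the increase, called the \emph{monotonicity cost}, is bounded has
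since been a central question about the measure. The closest result is due
to Kaiser, Kreutzer, Rabinovich and Siebertz~\cite{KKRS14}. They introduce
an intermediate class of weakly monotone strategies and turn such a strategy
for $k$ cops into a monotone one for $k^2$ cops. To our knowledge, no bound
for arbitrary strategies in terms of $k$ alone has been published.

The algorithmic side has been unsatisfactory as well. Amiri, Kreutzer and
Rabinovich~\cite{AKR16} proved that deciding DAG-width is
\textsc{PSpace}-complete and that optimal decompositions can have
super-polynomial size. They asked for fixed-parameter constant factor
approximations. The algorithm of~\cite{BDHKO12} needs time $n^{O(k)}$, and
the polynomial time approximation of Kintali, Kothari and
Kumar~\cite{KKK15} has ratio $O(\log^{3/2}n)$. A constant ratio in
polynomial time would imply $\mathrm{P}=\mathrm{NP}$, because DAG-width
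generalises tree width, for which Bonnet~\cite{Bonnet26} has ruled out such
an approximation.

We show that the monotonicity cost of the DAG-width game is linear: every
winning strategy for $k$ cops can be replaced by a monotone one for $314k$
cops (Theorem~\ref{thm:linear}). This is optimal up to the constant. It
also gives tangle-like obstructions that determine DAG-width within a
constant factor.

Building on this, we approximate DAG-width within a constant factor in time
$2^{O(k\log k)}n^{O(1)}$ (Theorem~\ref{thm:approx}). The algorithm returns
an object of polynomial size from which each move of a monotone winning
strategy can be computed in polynomial time. It does not list the bags of a
DAG decomposition; we return to this point in the conclusion.

\section{DAG-Width and the Game}

\subsection{Preliminaries}

Throughout, $G$ is a finite digraph with vertex set $V$ and $n=|V|\ge1$,
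and $k$ is a positive integer. A \emph{component} is a strongly connected
component. A set of vertices is strongly connected if the subgraph it
induces is. The set of vertices reachable from $v$ is $\Reach_G(v)$, and
$\one_R$ is the indicator function of a set $R$.

The \emph{boundary} $\bd R$ of $R\subseteq V$ consists of the vertices
outside $R$ that have an in-neighbour in $R$. The boundaries of $R\cap R'$
and $R\cup R'$ lie in $\bd R\cup\bd R'$, and
\[
 |\bd(R\cap R')|+|\bd(R\cup R')|\le|\bd R|+|\bd R'|\,.
\]
A strongly connected set that meets $R$ but not $\bd R$ is contained in $R$.

For $A\subseteq B\subseteq V$, a set $R$ is \emph{tight between $A$ and
$B$} if it minimises $|\bd R|$ subject to $A\subseteq R\subseteq B$. By the
inequality above, these sets are closed under union and intersection. The
smallest of them can be found by a maximum flow computation. The inequality
also has the following consequence, since $Z\cup R$ lies between $A$ and $B$.

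\begin{observation}\label{obs:uncross}
If $R$ is tight between $A$ and $B$ and $Z\subseteq B$, then
$|\bd(Z\cap R)|\le|\bd Z|$.
\end{observation}

\subsection{Cops and Robber}

A position of the game with $k$ cops is a pair $(C,r)$, where $C$ is the set
of at most $k$ vertices occupied by cops and $r\notin C$ is the vertex of
the robber. Initially $C=\emptyset$ and the robber picks $r$. In a round,
the cops announce a new set $C'$ of at most $k$ vertices. The robber then
moves to a vertex outside $C'$ that is reachable from $r$ in $G-(C\cap C')$.
If there is no such vertex, he is captured. He wins all infinite plays. The
\emph{cop number} $\cn(G)$ is the least $k$ for which the cops have a
winning strategy.

\paragraph{Monotone strategies}
The \emph{territory} of the robber is $Q=\Reach_{G-C}(r)$. A move is
\emph{monotone} if $\Reach_{G-(C\cap C')}(r)=Q$, and a strategy is monotone
if all its moves are. Berwanger et al.~\cite{BDHKO12} proved that the
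DAG-width $\DAGW(G)$ is the least $k$ such that $k$ cops have a monotone
winning strategy. We use DAG-width only through this characterisation. In
particular, $\cn(G)\le\DAGW(G)$.

We say that the cops \emph{occupy} a set $X$ if they announce
$C'=\bd Q\cup(X\cap Q)$. As $\bd Q\subseteq C$, this move is monotone. The
new territory is contained in $Q\setminus X$, and its boundary is contained
in $C'$. If $\bd N\subseteq X$ and the robber ends the round in $N$, then
his new territory lies in $N$.

\section{Covers and Layouts}

We first replace strategies by a static object. A \emph{partial $k$-cover}
is a sequence $\emptyset=R_0,R_1,\dots,R_m$ of sets with $|\bd R_j|\le k$
such that every $j\ge1$ comes with one of the following justifications:
\begin{enumerate}
\item[(C1)] $R_j\subseteq R_a\cup R_b$ for some $a,b<j$;
\item[(C2)] $R_j\subseteq R_a\cup\{v\}$ for some $a<j$ and $v\in V$.
\end{enumerate}
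The indices $a$ and $b$ are the \emph{premises} of $j$. The sequence is a
\emph{$k$-cover} if $R_m=V$. A set is \emph{covered} if it is contained in
some $R_j$.

\begin{lemma}\label{lem:extend}
Consider a partial $k$-cover and sets $Q,Z$ with $\bd Q\subseteq Z$ and
$|Z|\le k$. If all components of $G-Z$ that meet $Q$ are covered, then at
most $n$ sets can be appended so that $Q$ occurs in the sequence.
\end{lemma}
\begin{proof}
The set $Q\setminus Z$ is a union of components of $G-Z$ and has no edge to
any other component. Starting from $\emptyset$, add these components one at
a time in reverse topological order, using (C1). Then add the vertices of
$Q\cap Z$ one at a time, using (C2). All sets obtained have their boundary
in~$Z$.
\end{proof}

\begin{lemma}\label{lem:cover}
If $\cn(G)\le k$, then $G$ has a $k$-cover.
\end{lemma}
\begin{proof}
Partial $k$-covers can be concatenated, so there is one that contains every
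set occurring in any of them. We show that $\Reach_{G-C}(r)$ is covered
whenever the cops win from $(C,r)$. The proof is by induction on the number
of rounds they need.

Let $C'$ be their first move and $Q=\Reach_{G-(C\cap C')}(r)$. Then
$\bd Q\subseteq C'$. A component of $G-C'$ that meets $Q$ contains a vertex
$r'$ to which the robber can move. It lies in $\Reach_{G-C'}(r')$ and is
therefore covered by induction. By Lemma~\ref{lem:extend}, $Q$ is covered,
and hence so is its subset $\Reach_{G-C}(r)$.

It follows that all components of $G$ are covered. Now apply
Lemma~\ref{lem:extend} with $Q=V$ and $Z=\emptyset$.
\end{proof}

The next step orders the vertices. When $V$ is identified with
$\{1,\dots,n\}$, we write $\pre{j}$ for $\{1,\dots,j-1\}$, and $D_I$ for
$\pre{\min I}$ if $I$ is an interval. A \emph{$k$-layout} consists of such a
numbering and a binary tree of intervals. The root is $V$, the leaves are
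singletons, and every inner node is the disjoint union of its left child and
its right child, in this order. We require the following.
\begin{enumerate}
\item[(L1)] Every node $I$ satisfies $|\bd D_I\cap I|\le2k$.
\item[(L2)] If $I$ is an inner node or a left child, then there is a set $Y$
with $I\subseteq Y\subseteq D_I\cup I$ and $|\bd Y|\le k$.
\end{enumerate}
For each node $I$ as in (L2) we fix a set $Y_I$ that is tight between $I$
and $D_I\cup I$, and call it the \emph{hull} of $I$.

\begin{lemma}\label{lem:layout}
A $k$-cover of length $m$ can be turned into a $k$-layout in time polynomial
in $n$ and $m$.
\end{lemma}
\begin{proof}
We begin by uncrossing the cover, in the manner of the exactness argument
for branch decompositions in~\cite{RS91}. For $j=1,\dots,m$ in turn, let
$B_j$ be the right-hand side of the justification of $j$, formed from the
sets as already modified. Replace $R_j$ by a set that is tight between
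$R_j$ and $B_j$. Sets only grow and boundaries do not get larger, so we
still have a $k$-cover. Suppose that in a sequence $j_0,\dots,j_s$ each
index is a premise of the preceding one. Applying
Observation~\ref{obs:uncross} to $R_{j_i}$ and
$R_{j_{i+1}}\cap\dots\cap R_{j_s}\subseteq B_{j_i}$ for $i=s-1,\dots,0$ gives
\begin{equation}\label{eq:branch}
 |\bd(R_{j_0}\cap\dots\cap R_{j_s})|\le k\,.
\end{equation}

We list the vertices by a recursive procedure whose first call is
$(m,V,\emptyset)$. In a call $(j,W,D)$, the set $W\subseteq R_j$ is an
intersection as in~\eqref{eq:branch} with $j_s=j$, the set $D$ consists of
the vertices listed so far, and $|\bd D\cap W|\le2k$. The call lists
$W\setminus D$, and it returns at once if this set is empty.

If $j$ is justified by (C2), we call $(a,W\cap R_a,D)$ and then list $v$,
provided it lies in $W$ and is not yet listed. If $j$ is justified by (C1),
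let $W_a=W\cap R_a$ and $W_b=W\cap R_b$. As $W=W_a\cup W_b$, we may assume
that $W_a$ contains at least half of $\bd D\cap W$. We call $(a,W_a,D)$ and
then $(b,W_b,D\cup W_a)$. The second call is admissible because
\[
 \bd(D\cup W_a)\cap W_b\ \subseteq\
 \bigl((\bd D\cap W)\setminus W_a\bigr)\cup\bd W_a\,,
\]
and both parts on the right have at most $k$ elements.

Number the vertices in the order in which they are listed. The non-empty
sets $W\setminus D$, together with the singletons, form a binary tree of
intervals. Condition (L1) is the invariant of the calls, and it is trivial
for singletons. Every inner node and every left child is the set
$W\setminus D$ of some call, and $W$ witnesses (L2). The recursion has depth
at most $m$, and at each depth at most $n$ calls list anything.
\end{proof}

\begin{lemma}\label{lem:hulls}
In a $k$-layout, every intersection of hulls has at most $k$ boundary
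vertices.
\end{lemma}
\begin{proof}
Use induction on the number of hulls. Let $I$ be a node with largest
maximum among those involved. The intersection $Z$ of the other hulls lies
in $D_I\cup I$, so $|\bd(Z\cap Y_I)|\le|\bd Z|$ by
Observation~\ref{obs:uncross}.
\end{proof}

\section{Placing Additional Cops}

To confine the robber to a hull, the cops have to occupy its boundary. If he
escapes while they do so, the new cops may stay within his reach, and then
they cannot be removed. We have to prevent such cops from piling up behind a
small separator. Accordingly, we call a set $H$ \emph{linked below $z$} if
\[
 |H\cap R|\le10\,|\bd R|\qquad\text{for all }R\subseteq\pre{z}\,.
\]
This property passes to subsets of $H$ and to smaller values of $z$. It is
not affected by adding vertices $v\ge z$ to $H$.

Suppose that $H$ is linked and the cops would like to occupy a set $A$. The
next lemma lets them approach $A$ through a sequence of small separators.
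Any two consecutive separators can be added to $H$ without increasing the
constant $10$. The proof uses the node potentials of a flow problem with
convex costs, together with the monotonicity of submodular minimisers due to
Topkis~\cite{Topkis78}. We argue from scratch.

\begin{lemma}\label{lem:sweep}
Let $H$ be linked below $z$ and let $A\subseteq V$. One can compute in
polynomial time sets $\emptyset=M_1\subseteq M_2\subseteq\dots\subseteq M_z$
with $M_j\subseteq\pre{j}$ such that the sets
$X_j=(\bd M_j\cup A)\setminus M_j$ satisfy:
\begin{enumerate}
\item[(a)] $|X_j|\le|A|+|H|/8$ for all $j\le z$;
\item[(b)] $H\cup X_j\cup X_{j+1}$ is linked below $j$ for all $j<z$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{$j$-potential} is a function $p\colon V\to\{0,1,2,\dots\}$ that
vanishes outside $\pre{j}$. Let $h_p(v)$ be the maximum of $\one_A(v)$ and
the values $p(u)$ at the in-neighbours $u$ of $v$. The \emph{drop} at $v$ is
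$d_p(v)=h_p(v)-p(v)$. Put $g(d)=0$ for $d\le0$ and $g(d)=10d-2$ for $d\ge1$.
Thus $g$ is convex and non-decreasing: the first positive unit of drop costs
$8$ and each further unit costs $10$. Define
\[
 \Phi(p)=\sum_{v\in V}g(d_p(v))-\sum_{v\in H}p(v)\,.
\]

\emph{Minimisers exist.} Let $p$ be a $j$-potential with $j\le z$. Suppose
that $p$ omits a value $i\ge1$ but takes a larger one. Subtract $1$ on
$R=\{v:p(v)>i\}$. On $\bd R$ the drop was at least $2$ and decreases by $1$,
and $g(d_p(v))$ changes at no other vertex. So $\Phi$ changes by
$|H\cap R|-10|\bd R|\le0$. Hence $\Phi$ attains its minimum over the
$j$-potentials, and it does so at a potential with values at most $n$.

\emph{They can be chosen nested.} Write $\vee$ and $\wedge$ for pointwise
maximum and minimum. We have $h_{p\vee q}=h_p\vee h_q$ and
$h_{p\wedge q}\le h_p\wedge h_q$. Convexity gives
\[
 g\bigl((x\vee x')-(y\vee y')\bigr)+g\bigl((x\wedge x')-(y\wedge y')\bigr)
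 \le g(x-y)+g(x'-y')\,.
\]
Therefore $\Phi(p\vee q)+\Phi(p\wedge q)\le\Phi(p)+\Phi(q)$. If $q$ is an
optimal $(j+1)$-potential and $p$ is an optimal $j$-potential, then
$\Phi(p\vee q)\ge\Phi(q)$, so $p\wedge q$ is an optimal $j$-potential. We
obtain optimal $j$-potentials $p_j$ with $p_1\le\dots\le p_z$. Each is found
by minimising a submodular function on a product of at most $n$ chains
$\{0,\dots,n\}$, which takes polynomial time~\cite{GLS88}.

Let $M_j=\{v:p_j(v)>0\}$. Then $X_j$ is the set of vertices with potential
$0$ and positive drop. Let $O_j=V\setminus(M_j\cup X_j)$ be the set of
vertices with potential $0$ and drop $0$. As
$M_j\cup X_j=M_j\cup\bd M_j\cup A$, we have $O_{j+1}\subseteq O_j$. We now
compare $p_j$ with three other $j$-potentials.

First consider $p_j-\one_{M_j}$. At each vertex of $X_j\setminus A$ the drop
decreases by $1$, which saves at least $8$. The cost $g(d(v))$ can increase
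only at a vertex of $A\cap M_j$, and then by $8$. The second sum in $\Phi$
decreases by at most $|H|$. Optimality gives
$8|X_j\setminus A|\le8|A\cap M_j|+|H|$, and (a) follows.

Next let $R\subseteq\pre{j}$ and consider $p_j+\one_R$. The drop increases
only on $\bd R$, and by at most $1$. This costs at most $8$ at a vertex of
$O_j$ and at most $10$ elsewhere. The second sum increases by $|H\cap R|$, so
\begin{equation}\label{eq:old}
 |H\cap R|\le10\,|\bd R|-2\,|\bd R\cap O_j|\,.
\end{equation}

Finally consider $p_j+\one_{R\setminus M_j}$. This only raises some values
from $0$ to $1$. It therefore changes $h(v)$ only where $h(v)$ was $0$, and
then only to $1$. So the drop decreases by $1$ at every vertex of
$X_j\cap R$, saving at least $8$. The cost can increase only at vertices of
$\bd R\cap O_j$, by $8$ each. The second sum does not decrease, so
\begin{equation}\label{eq:new}
 |X_j\cap R|\le|\bd R\cap O_j|\,.
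\end{equation}

For $j<z$, inequality~\eqref{eq:new} for $j+1$ also applies to $R$ and gives
$|X_{j+1}\cap R|\le|\bd R\cap O_{j+1}|\le|\bd R\cap O_j|$. Adding this to
\eqref{eq:old} and \eqref{eq:new} proves (b).
\end{proof}

\section{The Monotonicity Cost is Linear}

In this section we fix a $k$-layout. The following lemma splits the
vertices below $z$ into two overlapping parts, each of which sees only a
fraction of the cops.

\begin{lemma}\label{lem:split}
Let $z\le n$, and let $H$ be linked below $z$ with $|H|\le200k$. There is a
node $I$ containing $z$ such that
\[
 |H\cap Y|\le100k\qquad\text{and}\qquad|H\cap(D_I\cup\bd D_I)|\le143k\,,
\]
where $Y=Y_I$ if $I$ is an inner node and $Y=\emptyset$ if $I=\{z\}$.
\end{lemma}
\begin{proof}
On the path from the root to $\{z\}$, let $I$ be the first inner node with
$|H\cap Y_I|\le100k$. If there is none, let $I=\{z\}$. If $I$ is the root,
then $D_I=\emptyset$ and we are done. Otherwise let $J$ be the parent of $I$.
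Fewer than $100k$ vertices of $H$ lie outside $Y_J$.

The set $Y_J\cap\bd D_J$ lies in $J$, so it has at most $2k$ elements by
(L1). Hence $Y_J\cap D_J$ has at most $3k$ boundary vertices. It is a subset
of $\pre{z}$, so it contains at most $30k$ vertices of $H$. Altogether,
$|H\cap(D_J\cup\bd D_J)|\le132k$.

If $I$ is the left child, then $D_I=D_J$. Otherwise $D_I=D_J\cup L$ for the
left child $L$. In that case $Y_L\subseteq\pre{z}$, so the set
$Y_L\cup\bd Y_L\supseteq L\cup\bd L$ contains at most $11k$ vertices of $H$.
\end{proof}

\begin{theorem}\label{thm:strategy}
If $G$ has a $k$-layout, then $314k$ cops have a monotone winning strategy.
Given the layout, each of its moves can be computed in polynomial time.
\end{theorem}
\begin{proof}
The cops play in phases. At the start of a phase they know a number $z$ and
sets $\Omega$ and $H$ such that the territory $Q$ satisfies the following
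invariant (INV).
\begin{itemize}
\item $Q\subseteq\Omega\cap\pre{z}$, where $\Omega$ is $V$ or an
intersection of hulls;
\item $\bd Q\subseteq H\cup\bd\Omega$;
\item $H$ is linked below $z$, and $|H|\le200k$.
\end{itemize}
By Lemma~\ref{lem:hulls}, $|\bd\Omega|\le k$. The cops first occupy the
vertex $n$. Then (INV) holds with $z=n$, $\Omega=V$ and $H=\{n\}$. We show
that each phase either captures the robber or restores (INV) with a smaller
$z$. This suffices, because a non-empty territory forces $z\ge2$.

\paragraph{Preparing a phase}
Let $Q_0$ be the territory at the start of the phase. Take $I$ and $Y$ from
Lemma~\ref{lem:split}, and put $D=D_I$ and $\ell=\min I$. Since $z\in I$, we
have $Q_0\subseteq D\cup I$ and $Q_0\subseteq D\cup Y$. By (L1) and (L2), the
set $A=(\bd D\cup\bd Y)\cap Q_0$ has at most $3k$ elements.
Lemma~\ref{lem:sweep} applied to $H$ and $A$ gives sets $M_j$ and $X_j$ with
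$|X_j|\le28k$. Define
\[
 N_j=\begin{cases}
 M_j&\text{if }j<\ell,\\
 M_j\cup D&\text{if }\ell\le j<z,\\
 \pre{z}&\text{if }j=z.
 \end{cases}
\]
Then $\emptyset=N_1\subseteq\dots\subseteq N_z$ and $N_j\subseteq\pre{j}$. By
the choice of $A$,
\begin{equation}\label{eq:seal}
 Q_0\cap\bd N_j\subseteq X_j\qquad\text{and}\qquad
 Q_0\cap\bd(N_j\cup Y)\subseteq X_j\,.
\end{equation}
For $j=z$ both left-hand sides are empty.

\paragraph{Playing a phase}
The cops run through the sets $N_j$ twice, once with $Y$ added and once
without, and the robber's position decides which of the two runs advances.
They keep counters $\alpha\le\beta$, initially both equal to $z$, with
\begin{equation}\label{eq:counters}
 Q\subseteq N_\beta\cap(N_\alpha\cup Y)\,.
\end{equation}
They repeat the following step. They occupy
$\bd N_{\beta-1}\cup\bd(N_{\alpha-1}\cup Y)$, and the robber moves to a
vertex $r$.
\begin{enumerate}
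\item If $r\in N_{\alpha-1}\cup Y$, they decrease $\alpha$ by one. If now
$\alpha=1$, they stop.
\item If $r\notin N_{\alpha-1}\cup Y$ and $\alpha<\beta$, then
$r\in N_\alpha\subseteq N_{\beta-1}$, and they decrease $\beta$ by one.
\item If $r\notin N_{\alpha-1}\cup Y$ and $\alpha=\beta$, they stop.
\end{enumerate}
In the first two cases the robber is in a set whose boundary has just been
occupied, so~\eqref{eq:counters} is preserved.

We count the cops. A vertex of $\bd Q$ either lies in $\bd Q_0$ or is a
vertex of $Q_0$ that was occupied during the phase. There are two kinds of
the latter. A vertex of the \emph{first kind} lies in $\bd N_j$ for some
$j\ge\beta-1$. If $j\ge\beta$, then it is outside $N_\beta$, and so it lies
in $\bd N_\beta$ by~\eqref{eq:counters}. Thus it belongs to
$X_{\beta-1}\cup X_\beta$ by~\eqref{eq:seal}. A vertex of the \emph{second
kind} lies in $\bd(N_j\cup Y)$ for some $j\ge\alpha-1$. It is outside $Y$
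and, as long as $\alpha\ge2$, the same argument puts it in
$X_{\alpha-1}\cup X_\alpha$. Hence every announced set is contained in
\[
 H\cup\bd\Omega\cup X_{\beta-1}\cup X_\beta\cup X_{\alpha-1}\cup X_\alpha\,,
\]
which has at most $200k+k+4\cdot28k=313k$ elements.

\paragraph{Ending a phase}
When the cops stop, we have $\beta\ge2$. Put $z'=\beta-1$, so that $z'<z$.
We define $\Omega'$ and a set $H_0\subseteq H$ according to how they stopped.

If they stopped with $\alpha=1$, then $Q\subseteq Y$. In particular $Y$ is
non-empty and hence a hull. Put $\Omega'=\Omega\cap Y$ and $H_0=H\cap Y$.
The vertices of $\bd Q$ outside $\Omega'$ lie in $\bd\Omega'$, and these
include all vertices of the second kind.

If they stopped by the third rule, then $r\in Q_0\setminus Y\subseteq D$ and
$r\notin N_{\alpha-1}$. This forces $\alpha-1<\ell$, so
$Q\subseteq N_\alpha\subseteq\pre{\ell}=D$. Put $\Omega'=\Omega$ and
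$H_0=H\cap(D\cup\bd D)$, and recall that $\alpha=\beta$.

In both cases $|H_0|\le143k$ and
\[
 Q\subseteq\Omega'\cap\pre{z'+1}\,,\qquad
 \bd Q\subseteq H_0\cup X_{z'}\cup X_{z'+1}\cup\bd\Omega'\,.
\]
The cops end the phase by occupying $z'$, which takes at most
$313k+1\le314k$ cops. Let $H'=H_0\cup X_{z'}\cup X_{z'+1}\cup\{z'\}$. This
set is linked below $z'$ by Lemma~\ref{lem:sweep}(b), and
$|H'|\le143k+56k+1\le200k$. So (INV) holds for $z'$, $\Omega'$ and $H'$.

All moves are monotone. The cops only have to remember $z$, $\Omega$, $H$,
$Q_0$ and the two counters, and all sets they use can be computed from these
in polynomial time.
\end{proof}

Lemmas~\ref{lem:cover} and~\ref{lem:layout} and Theorem~\ref{thm:strategy}
together give our main result.

\begin{theorem}\label{thm:linear}
Every digraph $G$ satisfies $\cn(G)\le\DAGW(G)\le314\,\cn(G)$.
\end{theorem}

A \emph{$k$-obstruction} is a family $\mathcal F$ of sets with at most $k$
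boundary vertices such that $\emptyset\in\mathcal F$, $V\notin\mathcal F$,
and the following holds: a set with at most $k$ boundary vertices belongs to
$\mathcal F$ whenever it is contained in the union of two members, or in the
union of one member and one vertex.

\begin{corollary}
If $G$ has a $k$-obstruction, then $\DAGW(G)>k$. If $G$ has none, then
$\DAGW(G)\le314k$.
\end{corollary}
\begin{proof}
A $k$-obstruction contains every set that occurs in a partial $k$-cover.
Conversely, these sets form a $k$-obstruction unless $V$ is among them. So
$G$ has a $k$-obstruction if and only if it has no $k$-cover. Now use
Lemmas~\ref{lem:cover} and~\ref{lem:layout} and Theorem~\ref{thm:strategy}.
\end{proof}

\section{Approximating DAG-Width}

By the previous sections, it is enough to find a cover of small width. The
rest of this section proves the following theorem.

\begin{theorem}\label{thm:approx}
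There is an algorithm that, given $G$ and $k$, runs in time
$2^{O(k\log k)}n^{O(1)}$ and either correctly reports that $\DAGW(G)>k$ or
returns a $6k$-layout. In the second case $\DAGW(G)\le1884k$, and the moves
of a monotone winning strategy for $1884k$ cops can be computed from the
layout in polynomial time.
\end{theorem}

Running the algorithm for $k=1,2,\dots$ until it first returns a layout
therefore determines $\DAGW(G)$ within a factor of $1884$.

In the lemmas below we assume that $G$ has a $k$-cover $R_0,\dots,R_m$. The
algorithms do not know this cover, and we use it only to show that they
succeed. If one of their searches fails, then $G$ has no $k$-cover, and
$\DAGW(G)>k$ by Lemma~\ref{lem:cover}.

We start with balanced separators, found by the usual method for tree width
and directed tree width~\cite{RS95,JRST01,CLMS22}.

\begin{lemma}\label{lem:separator}
Given a non-empty strongly connected set $S$, one can find in time
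$2^{O(k)}n^{O(1)}$ a non-empty set $X\subseteq S$ with $|X|\le3k+1$ such that
no component of $G[S]-X$ has more than $|S|/2$ vertices.
\end{lemma}
\begin{proof}
Call a component \emph{large} if it has more than $|S|/2$ vertices. Start
with $X=\emptyset$ and repeat the following while $G[S]-X$ has a large
component $B$. If $|X|\le3k$, add a vertex of $B$ to $X$.

If $|X|=3k+1$, find a set $R$ with $|\bd R|\le k$ and $k<|R\cap X|\le2k$. The
first $R_j$ that contains more than $k$ vertices of $X$ is such a set, and
we find one by a flow computation for each possible value of $R\cap X$. Let
$Z=\bd R\cap S$. If $G[S]-Z$ has no large component, return $Z$. Otherwise
its large component $B'$ is contained in $R$ or disjoint from $R$, so
$|X\cap B'|\le2k$. Replace $X$ by $Z\cup(X\cap B')$, which has at most $3k$
elements. A large component after this change lies in $B'$ and avoids the
old $X$, so it lies in $B$.

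The large component never grows, and it shrinks in at least every second
step. The final set is non-empty because $S$ is strongly connected.
\end{proof}

We use the lemma to define \emph{blocks}. The components of $G$ are blocks.
For a block $S$, let $X_S$ be the set given by Lemma~\ref{lem:separator};
the components of $G[S]-X_S$ are again blocks. There are at most $n$ blocks,
any two are nested or disjoint, and each vertex lies in at most
$1+\log_2n$ of them. If $W\neq\emptyset$ is strongly connected and $S$ is
the smallest block containing $W$, then $W$ meets $X_S$.

The algorithm builds a partial $6k$-cover and covers the blocks one after
another. From now on, ``covered'' refers to this partial cover. The next
lemma reduces the task of covering one more block to a problem about few
vertices.

\begin{lemma}\label{lem:terminals}
If some block is uncovered, then one can find in polynomial time an
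uncovered block $S$, a set $R\supseteq S$ with $|\bd R|\le3k$, and a set $T$
that meets $S$, such that $|T|\le3k(3k+1)(1+\log_2n)$ and every strongly
connected subset of $R\setminus T$ is covered.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the set of minimal uncovered blocks. These are pairwise
disjoint. We look for $S\in\mathcal M$ and $R\supseteq S$ with
\begin{equation}\label{eq:few}
 |\bd R|+|\{S'\in\mathcal M:S'\cap R\neq\emptyset\}|\le3k\,.
\end{equation}
For fixed $S$, the left-hand side is minimised by a flow computation, after
adding for each $S'\in\mathcal M$ a new vertex with edges from all of $S'$.

To see that such a pair exists, let $R_j$ be the first set of the $k$-cover
that contains a member of $\mathcal M$. No member is contained in the set of
a premise of $j$. So every member that meets $R_j$ contains a vertex of
$\bd R_a\cup\bd R_b$ in case (C1), and a vertex of $\bd R_a\cup\{v\}$ in case
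(C2). There are at most $2k$ such members, and $R_j$
satisfies~\eqref{eq:few}.

Call a block \emph{marked} if it contains a vertex of $\bd R$, or contains a
member of $\mathcal M$ that meets $R$. By~\eqref{eq:few}, there are at most
$3k(1+\log_2n)$ marked blocks. Let $T$ be the union of the sets $X_{S'}$ over
all marked $S'$. Since $S$ is marked, $T$ meets $S$.

Let $W\subseteq R\setminus T$ be non-empty and strongly connected, and let
$S'$ be the smallest block containing it. As $W$ meets $X_{S'}$, this block
is not marked. So it avoids $\bd R$ and is contained in $R$. If it were
uncovered, it would contain a member of $\mathcal M$ and would be marked.
Hence $S'$ is covered, and so is $W$.
\end{proof}

We cannot afford to try all subsets of $T$, but it is enough to know the
separators between them. For disjoint $A,B\subseteq T$, let $L(A,B)$ be the
smallest set that is tight between $A$ and $V\setminus B$. Describing a small
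separator by few vertices on either side is an idea used by Oum and
Seymour~\cite{OS07} for branch width.

\begin{lemma}\label{lem:few}
If $|\bd L(A,B)|\le k$, then $\bd L(A,B)=\bd L(A',B')$ for some
$A'\subseteq A$ and $B'\subseteq B$ with $|A'|\le2k$ and $|B'|\le k$.
\end{lemma}
\begin{proof}
We may assume $A\neq\emptyset$. Let $L=L(A,B)$ and $\lambda=|\bd L|$. By
Menger's theorem, there are $\lambda$ paths from $A$ to $B$ that meet $A$
only in their first vertices and are otherwise disjoint. Let $A_0$ and $B'$
be the sets of their first and last vertices. Every set between $A_0$ and
$V\setminus B'$ has at least $\lambda$ boundary vertices. So whenever
$A_0\subseteq A'\subseteq A$, the set $L(A',B')$ is contained in $L$ and has
exactly $\lambda$ boundary vertices, and it grows with $A'$.

For $u\in A$ let $L_u=L(A_0\cup\{u\},B')$. These sets are tight between
$A_0$ and $V\setminus B'$, so their union has $\lambda$ boundary vertices.
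The union contains $A$ and lies in $L$, so it equals $L$. For each
$v\in\bd L$ we can therefore choose $u\in A$ with $v\in\bd L_u$. Let $A'$
consist of $A_0$ and the chosen vertices. Then $\bd L\subseteq\bd L(A',B')$,
and both sets have $\lambda$ elements.
\end{proof}

\begin{lemma}\label{lem:closure}
For $S$, $R$ and $T$ as in Lemma~\ref{lem:terminals}, the partial $6k$-cover
can be extended so that $S$ is covered. At most $(|T|+1)^{O(k)}n^2$ sets are
appended, and the time needed is polynomial in this number and the length of
the partial cover.
\end{lemma}
\begin{proof}
Let $\mathcal Z$ consist of the singletons $\{v\}$ with $v\in T$ and of all
sets $\bd L(A,B)$ of size at most $k$, where $A,B\subseteq T$ are disjoint,
$|A|\le2k$ and $|B|\le k$. Then $|\mathcal Z|\le(|T|+1)^{O(k)}$ and
$\emptyset\in\mathcal Z$.

For a triple $Z_0,Z_1,Z_2\in\mathcal Z$, let
$Z=\bd R\cup Z_0\cup Z_1\cup Z_2$, so that $|Z|\le6k$. Call a vertex
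\emph{good} if it lies in $Z$ or its component in $G-Z$ is covered. Let $Q$
be the largest set of good vertices with $\bd Q\subseteq Z$. If $Q$ is not
covered, append it by Lemma~\ref{lem:extend}. Repeat this as long as some
triple gives an uncovered set. For a fixed triple, $Q$ can only grow as the
cover is extended, so each triple is used at most $n$ times.

Let $L_j=L(R_j\cap T,\,T\setminus R_j)$. Then $L_j\cap T=R_j\cap T$ and
$|\bd L_j|\le|\bd R_j|\le k$, so $\bd L_j\in\mathcal Z$ by
Lemma~\ref{lem:few}. We show by induction on $j$ that $L_j\cap R$ is covered
when the process ends. This is clear for $L_0=\emptyset$.

For $j\ge1$ take $Z_0=\bd L_j$ and $Z_1=\bd L_a$. Take $Z_2=\bd L_b$ in case
(C1) and $Z_2=\{v\}\cap T$ in case (C2). Then $\bd(L_j\cap R)\subseteq Z$.
Let $W$ be a component of $G-Z$ that meets $L_j\cap R$, and hence lies in it.
If $W$ avoids $T$, then it is covered by Lemma~\ref{lem:terminals}. Otherwise
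$W$ contains a vertex of $(R_j\cap T)\setminus Z$. This vertex lies in
$R_i\cap T\subseteq L_i$ for a premise $i$ of $j$. Since $W$ avoids
$\bd L_i$, we get $W\subseteq L_i\cap R$, which is covered by induction. So
all vertices of $L_j\cap R$ are good. Thus $L_j\cap R$ lies in the set $Q$
of this triple and is covered.

Finally, $L_m$ contains $T$ and has empty boundary. As $T$ meets the
strongly connected set $S$, we have $S\subseteq L_m\cap R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Compute the blocks. Start with the partial cover that consists of
$\emptyset$ alone, and apply Lemmas~\ref{lem:terminals}
and~\ref{lem:closure} until all blocks are covered. This takes at most $n$
rounds. If a search fails, or a round leaves its block uncovered, report
that $\DAGW(G)>k$.

Otherwise all components of $G$ are covered, and Lemma~\ref{lem:extend} with
$Q=V$ and $Z=\emptyset$ completes a $6k$-cover. We have
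$|T|=O(k^2(1+\log n))$ and $(1+\log n)^{k}\le2^{O(k\log k)}n^{O(1/k)}$ for
$k\ge2$, the case $k=1$ being polynomial. So the length of the cover and the
running time are bounded by $2^{O(k\log k)}n^{O(1)}$.
Lemma~\ref{lem:layout} turns the cover into a $6k$-layout within the same
bound, and Theorem~\ref{thm:strategy} gives the strategy for
$314\cdot6k=1884k$ cops.
\end{proof}

\section{Conclusion}

We proved that monotonicity costs only a constant factor in the DAG-width
game, and that DAG-width has a fixed-parameter constant factor
approximation. We did not optimise the constants. The best factor in
Theorem~\ref{thm:linear} lies between $4/3$ and $314$.

The question of~\cite{AKR16} is answered here for the width and for
strategies, but not for explicitly listed decompositions. The set $H$ in
Theorem~\ref{thm:strategy} depends on the history of the play, and we can
bound the number of bags in the resulting DAG decomposition only by
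$n^{O(k)}$. It remains open whether every digraph of DAG-width $k$ has a DAG
decomposition of width $O(k)$ with $f(k)\,n^{O(1)}$ bags.

\end{document}
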